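\documentclass[11pt]{amsart}
\usepackage[margin=2.55cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}}
\newc{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\tQ}{\widetilde{Q}}
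\newcommand{\CR}{\mathrm{CR}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\relint}{relint}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[A Genus-One Mirror Theorem without Positivity]{A Genus-One Mirror Theorem for Arbitrary Complete Intersections in Toric Stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the mirror theorem of Coates--Corti--Iritani--Tseng to genus one, for every smooth complete intersection in a projective toric Deligne--Mumford stack. The defining line bundles need be neither convex nor nef. The theorem computes all genus-one descendant invariants with ambient insertions, twisted sectors included, from hypergeometric series. For all Calabi--Yau hypersurfaces, and for all nef Calabi--Yau complete intersections, we reduce the answer to a closed determinantal formula valid in every dimension.
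\end{abstract}

\maketitle

\section{Introduction}

Let $\X$ be a toric Deligne--Mumford stack with projective coarse moduli space, and let $\iota\colon\Y\to\X$ be the zero locus of a transverse section $(s_1,\dots,s_r)$ of a sum of line bundles $\cE=\cE_1\oplus\dots\oplus\cE_r$. We seek formulas for the Gromov--Witten invariants of $\Y$. When the $\cE_j$ are convex, Coates--Corti--Iritani--Tseng \cite[Theorem~25]{CCIT19} showed that the $S$-extended $I$-function of $\Y$ lies on Givental's cone, and so computes genus-zero invariants. Wang \cite{Wang} and Zhou \cite{Zhou} removed the convexity hypothesis, and Janda--Sultani--Zhou \cite{JSZ} found the extensions that reach the twisted sectors of a non-convex $\Y$.

Our subject is the genus-one potential
\[
\cF_\Y(\bt)=\sum_{k,d}\frac{q^d}{k!}\bigl\langle \bt(-\psi),\dots,\bt(-\psi)\bigr\rangle^\Y_{1,k,d},
\qquad \bt\in H^\bullet_\CR(\Y)[z],
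\]
where degrees are measured in $H_2(\X;\QQ)$. For Calabi--Yau complete intersections in projective space it was computed by Zinger \cite{Zinger} and Popa \cite{Popa}, confirming the prediction of \cite{BCOV}. Kim--Lho \cite{KL} gave a proof by quasimaps, based on a localization formula for toric manifolds which Lho \cite{Lho} applied to two-parameter examples. Guo--Zhang--Zhou \cite{GZZ} treat Fano complete intersections in projective space. These quasimap arguments rest on the vanishing of $H^1(C,\cE)$ for unmarked genus-one quasimaps. The vanishing fails when some $\cE_j$ has degree zero or negative degree, and such degrees are unavoidable once twisted sectors are inserted, even if the $\cE_j$ are ample.

We prove a genus-one mirror theorem with \emph{no hypothesis on the line bundles} (Theorem~\ref{thm:main}). It expresses the ambient derivatives of $\cF_\Y$, along the $S$-extended $I$-function, through an explicit series $\cG$ which is a sum over the faces of a cone. This determines every genus-one descendant invariant with insertions from $\iota^*H^\bullet_\CR(\X)$ (Corollary~\ref{cor:all}). Under a geometric condition $\flat$, the potential simply equals $\cG$. The condition holds in the setting of \cite{CCIT19}, and also for every Calabi--Yau hypersurface of positive dimension. In the Calabi--Yau case we evaluate $\cG$ in closed form, in terms of minors of one hypergeometric matrix (Theorem~\ref{thm:CY}). We do not treat higher genus or general non-ambient insertions.

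The proof has two parts. We embed the total space of $\cE^\vee$ in a semi-projective toric stack, and compute the genus-one theory of the critical locus of $\sum p_js_j$ there (\S\ref{sec:Lefschetz}). This locus contains $\Y$, but without positivity it can have other components. We separate $\Y$ from them by means of a marked point constrained to lie on $\X$ (\S\ref{sec:mirror}).

Several ideas are borrowed. Fields $p_j$ and cosections come from \cite{CL,KiemLi}. The class $\cV$ in \S\ref{sec:Lefschetz} packages all the terms in Siebert's formula for the virtual class \cite{Siebert}. Lemma~\ref{lem:faces} is modelled on the local Euler--Maclaurin formula \cite{BV}. The master space in \S\ref{sec:mirror} is a variant of those in \cite{ZhouLG,GZZ}. Section~\ref{sec:CY} uses shift operators as in \cite{Ishift}, and its main identity is an analogue of that of Libgober--Wood \cite{LW}.

\section{Toric Deligne--Mumford Stacks in Genus One}

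\subsection{Configurations}

Let $N$ be a lattice of rank $n$ with dual $M$, and let $\TT=N\otimes\CC^\times$, with equivariant parameter $\lambda\in N_\CC$. A \emph{configuration} is a list $b_1,\dots,b_m\in N$ that spans $N_\RR$, together with generic heights $h\in\RR_{>0}^m$. A \emph{cell} is a set of the form $\{i:\chi(b_i)=h_i\}$, where $\chi\in M_\RR$ satisfies $\chi(b_i)\le h_i$ for all $i$. We identify a cell with the cone that it spans, and use the same word for non-generic heights. The cells form a simplicial fan $\Sigma$ with support $K=\sum_i\RR_{\ge0}b_i$.

A configuration is thus an extended stacky fan. It defines a semi-projective toric stack $\Z=[\CC^m/\!\!/_hG]$, where $G=\ker((\CC^\times)^m\to\TT)$. Let $\LL\subset\ZZ^m$ be the lattice of relations among the $b_i$. Let $\Lambda$ be the ring of power series in monomials $a^\beta=\prod a_i^{\beta_i}$, where $\beta\in\LL_\QQ$ lies in the extended Mori cone and has bounded denominators. For each face $\Gamma$ of $K$, the vectors in $\Gamma$ form a configuration in $N_\Gamma=N\cap\RR\Gamma$. We mark its invariants with a subscript $\Gamma$, and write $\Gamma^*=K^\vee\cap\Gamma^\perp$.

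The ring $H=H^\bullet_{\CR,\TT}(\Z)$ has a basis $y^b$, $b\in K\cap N$. The product $y^by^{b'}$ is $y^{b+b'}$ if $b,b'$ lie in a common cone, and is zero otherwise. Put $u_i=y^{b_i}$ if $\{i\}\in\Sigma$, and $u_i=0$ if not. Then $H$ is a free $\CC[\lambda]$-module via $\lambda=\sum u_ib_i$. Fix a homogeneous basis $\phi_k$.

\subsection{Hypergeometric Series}

For $b\in K$, let $\sigma(b)$ be the smallest cone containing $b$, and write $b=\sum w_i(b)b_i$ with $w(b)\in\RR^m_{\ge0}$ supported on $\sigma(b)$. Following \cite{BH,CCIT20}, for $b\in K\cap N$ we set
\begin{equation}\label{eq:I}
I_b=\sum_l a^{l+w(b)}\prod_{i=1}^m
\frac{\prod_{k\le0}(u_i+kz)}{\prod_{k\le l_i}(u_i+kz)}\;y^{\sum_i\langle -l_i\rangle b_i}.
\end{equation}
Here $\langle\cdot\rangle$ is the fractional part, $k\equiv l_i \bmod \ZZ$, and we expand in $z^{-1}$. The sum is over those $l\in\QQ^m$ with $\sum l_ib_i=-b$ for which $\sigma_l=\{i:l_i\notin\ZZ_{\ge0}\}$ belongs to $\Sigma$. The coefficients of $I_b$ lie in $\Lambda$. Its constant term $I_b^0$ is the summand $l=-w(b)$. The series $I_0$ is the extended $I$-function of $\Z$.

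Let $f=\sum a_ix^{b_i}$, and let $\hat\lambda=z\,x\partial_x+x\partial_xf$, an $N_\CC$-valued operator. The function $f-\lambda\cdot\log x$ has $\operatorname{rank}H$ critical points $x_\alpha$ at which all the $a^{w(b)}x^b$ stay finite in the large-radius limit. Write $f_\alpha$ for the critical values and $\Delta_\alpha$ for the Hessians in the coordinates $\log x$. Formal stationary phase expansion defines
\[
\int e^{(f-\lambda\cdot\log x)/z}g\,\frac{dx}{x}\sim(-2\pi z)^{n/2}e^{f_\alpha/z}\,\Phi_\alpha(g),
\qquad \Phi_\alpha(g)=\Delta_\alpha^{-1/2}\bigl(g(x_\alpha)+O(z)\bigr).
\]

\begin{thm}[{\cite[\S\S4,~6]{CCIT20}, \cite[Proposition~5.23]{Iglobal}}]\label{thm:toric}
There is a factorization $I_b=\mathbb{S}\,U_b$, in which $\mathbb S=1+O(z^{-1})$ is the inverse fundamental solution of the quantum connection of $\Z$ at a point $\tau$, and $U_b$ involves no negative powers of $z$. The map $U\colon a^{w(b)}x^b\mapsto U_b$ is an isomorphism from the completed $\Lambda[z]$-span of these monomials onto $H[z]\widehat\otimes\Lambda$, and it carries $\hat\lambda$ to $\lambda$. Put $g_k=U^{-1}(\phi_k)$ and $\Phi=(\Phi_\alpha(g_k))_{\alpha,k}$. Then the $f_\alpha$ are canonical coordinates, and
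\[
R(z)=\Phi(z)\Phi(0)^{-1}=1+R^1z+\cdots
\]
is the transpose of Givental's $R$-matrix for $\Z$.
\end{thm}

All of this is computed from \eqref{eq:I}, order by order, by Birkhoff factorization.

\subsection{Quasimaps}

By a quasimap we mean a $(0+)$-stable quasimap \cite{CCFK}. We write $[\,\cdot\,]_+$ for the part of a series with non-negative powers of $z$.

\begin{thm}[{\cite[\S1.11]{Zhou}}]\label{thm:Zhou}
Let $I=1+\cdots$ be the quasimap $I$-function of a smooth GIT stack quotient, and let $\mu=[zI-z]_+$. The generating function for genus-one quasimap invariants with insertions $\bt(-\psi)$ is $\cF(\mu+\bt)$.
\end{thm}

\begin{rmk}\label{rmk:lci}
For toric targets we use this equivariantly; Zhou's constructions commute with torus actions (cf.~\cite[\S2]{GZZ}). Zhou assumes that the affine scheme is lci, in order to have a perfect obstruction theory. The affine scheme presenting $\Y$ is lci when $r=1$, but need not be in general. We then follow \cite[\S2.3]{JSZ}, and apply the theorem with the perfect obstruction theory of the derived zero locus. Zhou's proof is unchanged.
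\end{rmk}

Let $Q_\beta$ be the stack of unmarked genus-one quasimaps to $\Z$ of class $\beta\ne0$. Its virtual dimension is $\sum\beta_i$, and it is proper over the affine toric variety $\operatorname{Spec}\CC[K^\vee\cap M]$. The domain curves are smooth or are cycles of rational curves. So their dualizing sheaf $\omega$ is pulled back from the Hodge bundle $\EE$. The class $\kappa=c_1(\EE)$ is pulled back from the $j$-line, so $\kappa^2=0$. Define, by $\TT$-equivariant integration,
\[
A(\lambda)=\sum_{\beta\neq0}a^\beta\int_{[Q_\beta]^\vir}1,
\qquad
B(\lambda)=\sum_{\beta\neq0}a^\beta\int_{[Q_\beta]^\vir}\kappa .
\]
Write $\partial_i=\partial/\partial a_i$. Let $\doteq$ denote equality up to $a_i^{-1}$ times a quantity independent of $a$. As $A$ and $B$ have no constant term, the next result determines them.

\begin{prop}\label{prop:Givental}
We have
\[
\partial_iA\doteq\sum_\alpha\Bigl(\frac1{48}\,\partial_i\log\Delta_\alpha+\frac12R^1_{\alpha\alpha}\,x_\alpha^{b_i}\Bigr),
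\qquad
\partial_iB\doteq\frac1{24}\sum_\alpha x_\alpha^{b_i}.
\]
\end{prop}

\begin{proof}
Theorem~\ref{thm:Zhou} and the Dijkgraaf--Witten formula \cite{DW} give
$A=F^1(\tau)-\frac1{24}\log\det(U_0|_{z=0}\,\star_\tau)$, where $F^1$ is the primary potential. Givental's formula \cite{Givental}, which holds for $\Z$ by \cite[\S5.5]{Iglobal}, is
\[
dF^1=\sum_\alpha\bigl(\tfrac1{48}d\log\Delta'_\alpha+\tfrac12R^1_{\alpha\alpha}df_\alpha\bigr),
\]
where $1/\Delta'_\alpha$ is the self-pairing of the $\alpha$th idempotent. By the Divisor Equation it also holds in the Novikov directions, up to constants. The eigenvalues of $U_0|_{z=0}\,\star_\tau$ are $(\Delta'_\alpha/\Delta_\alpha)^{1/2}$, and $\partial_if_\alpha=x_\alpha^{b_i}$. This gives the first formula. Now apply it to $\Z\times\CC$, with weight $\lambda_0$ on $\CC$. This replaces $A$ by $A-B/\lambda_0$ and, by Stirling's formula, $R^1$ by $R^1-1/(12\lambda_0)$. The second formula follows.
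\end{proof}

\section{A Lefschetz Formula for Critical Loci}\label{sec:Lefschetz}

\subsection{Extended Presentations}

We assume that $r\geq1$, that $\Y\ne\varnothing$, and that $\X$ has trivial generic stabilizer. The last assumption loses nothing. Any $\X$ is a transverse intersection of toric divisors in a split projective bundle over $\X$ with trivial generic stabilizer, and all Chen--Ruan classes extend to that bundle.

Let $N$ be the lattice of the toric stack $\cE^\vee$. Let $\be_1,\dots,\be_r\in N$ be the ray vectors of the fibre coordinates $p_1,\dots,p_r$, and put $\be=\sum\be_j$. The function $W=\sum p_js_j$ is a linear combination of characters $\chi\in M$, each with $\chi(\be)=1$. Let $K_W\subset N_\RR$ be the cone on which all these characters are non-negative. It contains the fan of $\cE^\vee$.

Choose a finite list $S$ in $K_W\cap N$, and let $b_1,\dots,b_m$ consist of the ray vectors of $\cE^\vee$ together with $S$. Omitting the $\be_j$ and reducing modulo them gives an $S$-extended stacky fan for $\X$, with the same group $G$. Choose generic heights $h$ in the GIT chamber of $\X$. Then $\Z$ contains $\cE^\vee$ as an open substack. Since $\X$ is proper, $\be$ lies in the interior of $K$.

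Because $K\subset K_W$, the function $W$ extends to a $G$-invariant polynomial on $\CC^m$, linear in the $p_j$. Its coefficients extend the $s_j$, and so present $\Y$ as a GIT quotient. Let $I^S_\Y(q,z)$ be the quasimap $I$-function of this presentation, and put $\mu^S=[zI^S_\Y-z]_+$. It is given explicitly in \cite{Wang}; see the proof of Corollary~\ref{cor:all}. In the convex case, with $S$ in the fan of $\cE^\vee$, $zI^S_\Y$ is the function of \cite{CCIT19} at $t=0$. We identify the two sets of variables by
\[
a^\beta=e^{\pi\sqrt{-1}\sum_j\cE_j\cdot\beta}\,q^\beta .
\]

\subsection{The Sum over Faces}

Fix a rational inner product on $N_\RR$, and let $\pr_\Gamma$ be the orthogonal projection onto the span of $\Gamma$. For faces $\Gamma'\le\Gamma$ put
\[
v_{\Gamma/\Gamma'}(\lambda)=\int_{\Gamma^\vee\cap\Gamma'^\perp}e^{-\chi(\lambda)}\,d\chi ,
\]
where duals are taken in $N_\Gamma$ and $d\chi$ is the lattice measure. This is a rational function of degree $\dim\Gamma'-\dim\Gamma$. The number $v_{K/\Gamma}(\be)$ is the normalized volume of $\{\chi\in\Gamma^*:\chi(\be)\le1\}$.

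\begin{defn}\label{def:G}
Retain in $A_\Gamma$ and $B_\Gamma$ only the terms with $\sum\beta_i=0$, and set
\begin{align*}
\bar A_\Gamma&=A_\Gamma(\lambda)+\sum_{\Gamma'\text{ a facet of }\Gamma}v_{\Gamma/\Gamma'}(\lambda)\,B_{\Gamma'}(\pr_{\Gamma'}\lambda),\\
\cG&=\sum_{\Gamma\le K}(-1)^{\dim\Gamma^*}\,v_{K/\Gamma}(\be)\,\bigl(\bar A_\Gamma+B_\Gamma(\pr_\Gamma\be)\bigr).
\end{align*}
For $b\in K\cap N$, adjoin $b$ to $S$ with a large height, and let $\cG_b$ be the coefficient of the first power of the new variable in the resulting series $\cG$.
\end{defn}

We will see that $B_\Gamma$ is linear in $\lambda$ and that $\bar A_\Gamma$ is independent of $\lambda$.

Let $V_\Gamma$ be the affine toric variety of the cone $\Gamma$ in $N_\Gamma$. For $\Gamma'\le\Gamma$ it has an open subset $V_{\Gamma'}\times O_{\Gamma'}$, where the orbit $O_{\Gamma'}$ is a torus of dimension $k=\dim\Gamma-\dim\Gamma'$. This gives a restriction map of equivariant Chow groups $A_*^{\TT_\Gamma}(V_\Gamma)\to A_*^{\TT_{\Gamma'}}(V_{\Gamma'})$. Call a family $\xi_\Gamma\in A_*^{\TT_\Gamma}(V_\Gamma)[t]$ \emph{compatible} if $\xi_\Gamma$ always restricts to $t^k\xi_{\Gamma'}$.

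\begin{lem}\label{lem:faces}
For a compatible family there are polynomials $\nu_\Gamma(\lambda,t)$ such that, for all $\Gamma$,
\[
\int\xi_\Gamma=\sum_{\Gamma'\le\Gamma}t^{\dim\Gamma-\dim\Gamma'}\,v_{\Gamma/\Gamma'}(\lambda)\,\nu_{\Gamma'}(\pr_{\Gamma'}\lambda,t).
\]
In particular, on the line $\lambda=-t\be$,
\begin{equation}\label{eq:line}
\int\xi_K=\sum_\Gamma(-1)^{\dim\Gamma^*}v_{K/\Gamma}(\be)\,\nu_\Gamma(-t\pr_\Gamma\be,t).
\end{equation}
\end{lem}

\begin{proof}
Polynomials in $\pr_{\Gamma'}\lambda$ map isomorphically onto the equivariant Chow group of $O_{\Gamma'}$. By excision, every class on $V_\Gamma$ is therefore a sum $\sum_{\Gamma'}P_{\Gamma'}(\pr_{\Gamma'}\lambda)[\overline O_{\Gamma'}]$. The expression is unique: if $\Gamma'$ is minimal with $P_{\Gamma'}\ne0$, then restricting to $V_{\Gamma'}$ and integrating returns $P_{\Gamma'}$. Restriction respects these expressions. So the coefficient of $[\overline O_{\Gamma'}]$ in $\xi_\Gamma$ is $t^k\nu_{\Gamma'}$, where $\nu_{\Gamma'}$ is the coefficient of the fixed point in $\xi_{\Gamma'}$. Finally $\int[\overline O_{\Gamma'}]=v_{\Gamma/\Gamma'}$.
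\end{proof}

\subsection{Quasimaps with Fields}

For a line bundle $L$ and $b\in N$, let $L^b$ denote the induced $\TT$-bundle. A quasimap to $\Z$ consists of a twisted curve $C$, line bundles $L_i$ with sections $\varphi_i$, and a trivialization of $\bigotimes L_i^{b_i}$. Let $\tQ_\beta$ be defined like $Q_\beta$, but with an isomorphism $\bigotimes L_i^{b_i}\cong\omega^{\be}$ instead. Then $W(\varphi)$ is a section of $\omega$, and
\[
dW\colon\bigoplus_iH^1(C,L_i)\to H^1(C,\omega)=\CC
\]
defines a cosection of the obstruction sheaf \cite{CL,FJR}. By Serre duality it vanishes exactly where $\varphi$ maps generically into the critical locus $\Crit\subset\Z$ of $W$. We obtain a class $[\tQ_\beta]^\loc$ supported on that locus \cite{KiemLi}.

Transversality gives $\Crit\cap\,\cE^\vee=\Y$, so $\Y$ is open and closed in $\Crit$. We use the following comparison theorem of Kim--Oh \cite[Theorem~1.2]{KO}, which allows markings. When the $p_j$ are sections of $\cE_j^\vee\otimes\omega$, the part of the localized class lying over $\Y$ is $(-1)^{\chi(C,\cE)}$ times the virtual class of quasimaps to $\Y$.

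\begin{prop}\label{prop:Lefschetz}
If $\Crit$ is proper then $\sum_{\beta\ne0}a^\beta\deg[\tQ_\beta]^\loc=\cG$.
\end{prop}

\begin{proof}
Fix $\beta$ with $\sum\beta_i=0$. On $Q_\beta$ or $\tQ_\beta$, choose an equivariant resolution $F_0\to F_1$ of the virtual tangent complex, and let $\mathfrak C\subset F_1$ be the Behrend--Fantechi cone. Let a further $\CC^\times$, with parameter $t$, scale the fibres of $F_1$. It preserves $\mathfrak C$. Define the $\TT\times\CC^\times$-equivariant class
\[
\cV=0^!_{F_1}[\mathfrak C].
\]
This is polynomial in $t$, and is the virtual class at $t=0$. It is independent of the resolution for the same reason that the virtual class is.

The function $W$ has weight one for the cocharacter $\be$. Hence the cosection on $F_1$ is invariant under the subgroup $\CC^\times\subset\TT\times\CC^\times$ given by $\lambda=-t\be$. The localized Gysin map of \cite{KiemLi}, applied equivariantly to $[\mathfrak C]$, gives a lift of $[\tQ_\beta]^\loc$ whose push-forward to $\tQ_\beta$ is $\cV|_{\lambda=-t\be}$. This lift has dimension zero. Its support lies over the origin of $V_K$, because $\Crit$ is proper and $\be$-invariant, and so is proper. The $\be$-fixed locus also lies over the origin. Thus $\int_{\tQ_\beta}\cV$ can be restricted to the line $\lambda=-t\be$, where it equals $\deg[\tQ_\beta]^\loc$.

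Since $\omega$ is pulled back from $\EE$, the stack $\tQ_\beta$ is the twist of $Q_\beta$ by the $\TT$-bundle $\EE^{\be}$. The two stacks have the same fixed loci, and their equivariant classes correspond under $\lambda\mapsto\lambda+\kappa\be$. As $\kappa^2=0$,
\[
\int_{\tQ_\beta}\cV=\int_{Q_\beta}\cV+\partial_\be\int_{Q_\beta}\kappa\cV ,
\]
where $\partial_\be$ is the derivative in $\lambda$ along $\be$.

Now consider the proper maps $\pi\colon Q_{\Gamma,\beta}\to V_\Gamma$. Over $V_{\Gamma'}\times O_{\Gamma'}$ the target is the product of the target for $\Gamma'$ with the torus $O_{\Gamma'}$. Maps to this torus are constant, with obstruction bundle $\EE^\vee\otimes T O_{\Gamma'}$. Hence $\cV_\Gamma$ restricts to
\[
(t-\kappa)^k\cV_{\Gamma'}=(t^k-kt^{k-1}\kappa)\cV_{\Gamma'}.
\]
It follows that $\xi^1_\Gamma=\pi_*(\kappa\cV_\Gamma)$ and $\xi^0_\Gamma=\pi_*\cV_\Gamma+\partial_t\xi^1_\Gamma$ are compatible families. For dimensional reasons the associated polynomials $\nu^1_\Gamma$ are linear forms and the $\nu^0_\Gamma$ are constants. Setting $t=0$ in Lemma~\ref{lem:faces} identifies them, for the coefficient of $a^\beta$, as
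\[
\nu^1_\Gamma=B_\Gamma(\lambda)+c_\Gamma t,\qquad \nu_\Gamma^0=\bar A_\Gamma+c_\Gamma ,
\]
with unknown numbers $c_\Gamma$. This proves the assertions after Definition~\ref{def:G}. Finally,
\[
\int_{\tQ_\beta}\cV=\int\xi^0_K-(\partial_t-\partial_\be)\int\xi^1_K ,
\]
and $\partial_t-\partial_\be$ is differentiation along the line $\lambda=-t\be$. Apply \eqref{eq:line}. The $c_\Gamma$ cancel, and what remains is the coefficient of $a^\beta$ in $\cG$.
\end{proof}

\section{A Genus-One Mirror Theorem for Toric Complete Intersection Stacks}\label{sec:mirror}

\subsection{Classes with Compact Support}

Let $H^\circ\subset H$ be the ideal spanned by the $y^b$ with $b$ in the interior $K^\circ$ of $K$. Let $H_c=H^\circ/\lambda H^\circ$, a finite-dimensional graded space. If $b\in K^\circ$, then in each term of \eqref{eq:I} the span of $\sigma_l$ contains the interior point $b+\sum_{i\notin\sigma_l}l_ib_i$. So $I_b$ takes values in $H^\circ$. In this section we regard it as $H_c$-valued.

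Push-forward along the zero section defines $\jmath_*\colon H^\bullet_\CR(\X)\to H_c$. Explicitly, it lifts a class to the corresponding sector of $\cE^\vee$, and multiplies by $y^{\be_j}$ for each $j$ such that $\cE_j$ has age zero on that sector.

\begin{lem}\label{lem:span}
The constant terms $I^0_b$, $b\in K^\circ\cap N$, span $H_c[z]$ over $\CC$. Hence each element of $H_c[z]$ is a sum $\sum_bc_b[I_b]_+$ with $c_b\in\Lambda$ tending to zero.
\end{lem}

\begin{proof}
Call $b$ \emph{reduced} if all $w_i(b)\le1$. If $w_i(b)>1$ then $y^b=u_iy^{b-b_i}$, and a linear relation rewrites $u_i$ in terms of the $u_j$ with $j\notin\sigma(b)$. Repeating this shows that the $y^b$ with $b$ reduced span $H_c$. For reduced $b$, and $i\in\sigma(b)$,
\[
I^0_{b+kb_i}=y^b\prod_{j=0}^{k-1}\bigl(u_i-(w_i(b)+j)z\bigr).
\]
This is a non-zero multiple of $z^ky^b$ plus terms of higher cohomological degree. Descending induction on that degree proves the first claim. The second follows by successive approximation.
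\end{proof}

\subsection{Exchanging a Light Point for a Marking}

Suppose that $\Crit$ is proper. For reduced $b\in K^\circ\cap N$, let $\tQ(b)$ be the stack of one-pointed genus-one quasimaps with $\bigotimes L_i^{b_i}\cong\omega_{\log}^\be$, subject to two conditions at the marking $\bullet$:
\begin{itemize}
\item each $L_i$ has age $\langle w_i(b)\rangle$;
\item $\varphi_i$ vanishes for each $i\in\sigma(b)$, and is regarded as a section of $L_i(-\bullet)$.
\end{itemize}
Every monomial of $W$ involves a variable in $\sigma(b)$, since $b$ is interior. So $W(\varphi)$ is again a section of $\omega$, and we have a localized class. Its support is proper in each degree \cite{FJR}. Let $u_i$ act as $c_1(L_i|_\bullet)$. For a polynomial $P$ put
\begin{equation}\label{eq:Theta}
\Theta\bigl(P(u,z)\,y^b\bigr)=\sum_la^l\int_{[\tQ(b)_l]^\loc}P(u,-\psi),
\end{equation}
where $l$ is the vector of degrees of the $L_i$.

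This defines a linear functional on $H_c[z]$. Indeed, $H^\circ$ has a basis of products $P y^b$, where $b$ is reduced and $P$ is a monomial in the $u_i$ with $i\in\sigma(b)$. If $i\notin\sigma(b)$, the zero locus of $\varphi_i(\bullet)$ is $\tQ(b+b_i)$ when $u_iy^b\ne0$, and is empty otherwise. The obstruction theories and cosections are compatible, so \eqref{eq:Theta} holds for all $P$ by virtual pull-back \cite{CKL}. Finally $\sum u_ib_i$ acts as zero, because $\omega_{\log}|_\bullet$ is trivial.

Since $\omega_{\log}$ has degree one on one component and is trivial on the others, the exponents $l$ lie in finitely many translates of the Mori cone. So $\Theta$ extends continuously over $\Lambda$.

\begin{prop}\label{prop:light}
For $b\in K\cap N$ we have $a^{w(b+\be)}\,\cG_b=\Theta\bigl([I_{b+\be}]_+\bigr)$.
\end{prop}

\begin{proof}
Adjoin $b$ to $S$. This does not change $\Z$ or $\Crit$. In degree one, the new coordinate vanishes at a single smooth untwisted point $\star$. By Proposition~\ref{prop:Lefschetz}, $\cG_b$ is thus the generating series of localized degrees for data $(C,\star,L,\varphi)$ with
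\begin{equation}\label{eq:light}
\bigotimes L_i^{b_i}\cong\omega^\be\otimes\cO(-\star)^b .
\end{equation}
Here $C$ has no rational tails, and $\star$ is allowed to be a base point.

\emph{The master space.} Let $\cM$ parametrize such data, of a fixed degree, together with a covector $\zeta\in T^*_\star C$. We now also allow $\star$ to lie on the last component $C_\star$ of a chain of rational curves attached to the genus-one core, provided that $\zeta\ne0$. We require $\varphi$ to be semistable at nodes and generic points, and non-constant on each component where $\omega(\star)$ has degree zero. Then $\cM$ is a Deligne--Mumford stack. It has the obstruction theory $\bigoplus R\Gamma(C,L_i)$ relative to the smooth stack of data $(C,\star,\zeta,L)$, and the cosection $dW$. Scaling $\zeta$ gives a $\CC^\times$-action that preserves the cosection.

The degeneracy locus is proper. To see this, take the universal curve over the proper stack $\PP(\EE\oplus\cO)\to\overline{\cM}_{1,1}$, and blow up the marking over the section at infinity. The triples $(C,\star,\zeta)$ are exactly the fibres of this family, with chains inserted at nodes and with twisted nodes. Given a point of the degeneracy locus over a punctured disc, first extend its image in $\PP(\EE\oplus\cO)$. The fields then give a rational section of a bundle whose fibre is the projective coarse space of $\Crit$. Now apply the usual valuative argument for quasimaps \cite{CCFK,FJR}, component by component. After base change there is a unique minimal insertion of chains at the nodes that makes the section regular near all nodes. Twisting the nodes lifts it to $\Crit$. The bundles and fields extend uniquely across the remaining smooth points by Hartogs' theorem.

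\emph{Fixed loci.} The locus $\zeta=0$ is the space computing $\cG_b$. Its normal bundle has Euler class $z+\psi_\star$.

At any other fixed point, $\star$ lies on a tail $C_\star$ which is scaled with weight $z$ at $\star$. Write $C=C'\cup_\bullet C_\star$, and put $l_i=\deg L_i|_{C_\star}$. On $C_\star$ we have $\omega\cong\cO(-\star)$, so \eqref{eq:light} gives $\sum l_ib_i=-b-\be$. The section $\varphi_i|_{C_\star}$ is a multiple of the monomial vanishing to order $l_i$ at $\star$, and is zero if $i\in\sigma_l$. Semistability at the node gives $\sigma_l\in\Sigma$. So these fixed loci are indexed by the terms of $I_{b+\be}$.

Put $b(l)=\sum_{i\in\sigma_l}(1-\langle l_i\rangle)b_i$, and let $o$ be the order of the node. Restriction to $C'$ makes the fixed locus a $\mu_o$-gerbe over $\tQ(b(l))$. The sequence
\[
0\to L_i|_{C'}(-\bullet)\to L_i\to L_i|_{C_\star}\to0
\]
shows that the fixed obstruction theory and the cosection are those of $\tQ(b(l))$. The moving part consists of the smoothing of the node, with Euler class $(-z-\psi)/o$, and the moving part of $\bigoplus R\Gamma(C_\star,L_i)$. The latter has inverse Euler class
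\[
P_l=\prod_i\frac{\prod_{l_i<k<0}(u_i+kz)}{\prod_{0<k\le l_i}(u_i+kz)},\qquad k\equiv l_i\bmod\ZZ .
\]
The factors of $o$ cancel, and $\sum_la^lP_l\,y^{b(l)}=a^{-w(b+\be)}I_{b+\be}$.

The equivariant degree of $[\cM]^\loc$ is polynomial in $z$. So the coefficient of $z^{-1}$ in the localization formula of \cite{CKL} vanishes. The coefficient of $z^{-1}$ in $P_l/(z+\psi)$ is $[P_l]_+$ evaluated at $z=-\psi$, and the result follows.
\end{proof}

\subsection{Mirror Theorem}

We say that \emph{condition $\flat$} holds if $\Crit=\Y$. Note that one can always arrange that $K=K_W$, by enlarging $S$. The original $I$-function is recovered by setting the new variables to zero.

\begin{thm}\label{thm:main}
Let $\Y$ be the zero locus of a transverse section of any sum $\cE$ of line bundles on a projective toric Deligne--Mumford stack $\X$.
\begin{enumerate}
\item Choose $S$ so that $K=K_W$. Let $\gamma\in H^\bullet_\CR(\X)[z]$ be supported on a sector where $\cE$ has age $\vartheta$. Then there are $c_b\in\Lambda$, tending to zero, with $\jmath_*\gamma=\sum_{b\in K\cap N}c_b\,[I_{b+\be}]_+$. For any such $c_b$,
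\[
\frac{d}{ds}\Big|_{s=0}\cF_\Y\bigl(\mu^S+s\,\iota^*\gamma\bigr)
=e^{-\pi\sqrt{-1}\,\vartheta}\sum_bc_b\,a^{w(b+\be)-w(\be)}\,\cG_b .
\]
\item For any $S$ that satisfies condition $\flat$, we have $\cF_\Y(\mu^S)=\cG$.
\end{enumerate}
\end{thm}

\begin{proof}
For unmarked genus-one curves $\chi(C,\cE)=\sum_j\cE_j\cdot\beta$. So (2) follows from Proposition~\ref{prop:Lefschetz}, the theorem of Kim--Oh, and Theorem~\ref{thm:Zhou}.

For (1), deformation invariance lets us take the non-zero coefficients of $W$ to be generic. The monomials of $W$ generate the cone $K^\vee$, so their common zero locus is the fibre of $\Z\to V_K$ over the origin. Away from this fibre $\{W=0\}$ is smooth, by Bertini's theorem. Also $\Crit\subset\{W=0\}$, by homogeneity. Hence $\Crit$ is proper.

Each monomial $\chi$ of $W$ has $\chi(\be)=1$. Therefore $K^\circ\cap N=\be+(K\cap N)$, and the $c_b$ exist by Lemma~\ref{lem:span}. Proposition~\ref{prop:light} gives
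\[
\Theta(\jmath_*\gamma)=\sum_bc_b\,a^{w(b+\be)}\cG_b .
\]
In the space that defines $\Theta(\jmath_*\gamma)$, all the $p_j$ vanish at the marking. So they are sections of $\cE_j^\vee\otimes\omega$, and the marking maps to $\X$. On the degeneracy locus the marking therefore maps to $\Y$. The complement of the base points in $C$ is connected, and $\Y$ is open and closed in $\Crit$. So the whole degeneracy locus lies over $\Y$. Here $l=\beta+w(\be)$ and $\chi(C,\cE)=\sum_j\cE_j\cdot\beta-\vartheta$, and the theorem of Kim--Oh gives
\[
\Theta(\jmath_*\gamma)=e^{\pi\sqrt{-1}\,\vartheta}a^{w(\be)}\sum_\beta q^\beta\bigl\langle\iota^*\gamma(-\psi)\bigr\rangle^{\Y,\,0+}_{1,1,\beta}.
\]
Now apply Theorem~\ref{thm:Zhou}.
\end{proof}

\begin{cor}\label{cor:all}
Theorem~\ref{thm:main}(1) determines all genus-one descendant invariants of $\Y$ with insertions from $\iota^*H^\bullet_\CR(\X)$.
\end{cor}

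\begin{proof}
Let $b\in K^\circ\cap N$ be reduced and lie in the fan of $\cE^\vee$. It determines a toric stratum in a sector of $\X$, on which $s_j$ vanishes identically unless the $\be_j$-coordinate of $b$ equals $1$. Let $\rho(y^b)\in H^\bullet_\CR(\Y)$ be the localized top Chern class of the remaining $s_j$ on this stratum, with a sign $-1$ for each of them. Put $\rho(y^b)=0$ for $b$ outside the fan of $\cE^\vee$. These classes are compatible with multiplication by the $u_i$. They therefore define a map $\rho\colon H_c\to H^\bullet_\CR(\Y)$, with $\rho\jmath_*=\pm\iota^*$ on each sector. The formula for $I^S_\Y$ in \cite[\S1.1]{Wang} says that the coefficient of $q^\beta$ in $I_\Y^S$ is, up to sign, the image under $\rho$ of the coefficient of $a^\beta$ in $I_\be$.

Thus $\mu^S$ takes values in $\rho(H_c)[z]$. It is a power series in the Novikov variables of $\X$ and in one variable $x_b$ for each $b\in S$, as in \cite{CCIT19}. If $b+\be$ lies in the fan of $\cE^\vee$, the coefficient of $x_b$ is $\pm\rho(I^0_{b+\be})$. For other $b$ we have $\rho(I^0_{b+\be})=0$. So by Lemma~\ref{lem:span}, these coefficients span $\rho(H_c)[z]$. Given a formal ambient $\bt$, we can therefore solve $\mu^S=\bt$ for the $x_b$ to any finite order, with $S$ finite. The theorem then gives all ambient derivatives of $\cF_\Y$ at $\bt$ to that order. Invariants without insertions follow from the Divisor Equation.
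\end{proof}

\subsection{Condition $\flat$}

Call a configuration \emph{Calabi--Yau} if there is $c\in M$ with $c(b_i)=1$ for all $i$. For a presentation of $\Y$, this means that $\det\cE$ is anticanonical and that $S$ lies in the hyperplane $c=1$.

\begin{lem}\label{lem:flat}
Condition $\flat$ holds in each of the following cases:
\begin{enumerate}
\item the $\cE_j$ are nef, and $S$ lies in the support of the fan of $\cE^\vee$;
\item $\Y$ is a hypersurface of positive dimension, and the configuration is Calabi--Yau.
\end{enumerate}
\end{lem}

\begin{proof}
In case (1) the support is convex and equals $K$, so $\Z=\cE^\vee$.

In case (2) we show that $\Crit$ is connected. The complex $(\Omega_\Z^\bullet,dW\wedge)$ is exact off $\Crit$, so its hypercohomology is a direct sum over the connected components of $\Crit$. The invariant volume form multiplied by the character $c$ is nowhere zero and has $\be$-weight one. It has non-zero image in each summand of $\mathbb H^n$. So the number of components is at most the sum over $i$ of the dimension of the weight $1-i$ part of $H^i(\Z,\Omega^{n-i})$.

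Ishida's complex resolves $\Omega^p$ by structure sheaves of toric strata, and these have no higher cohomology. Hence only characters in $K^\vee$ occur in $H^q(\Omega^p)$. The part of character zero is the $(p,q)$-part of $H^\bullet(\Z)$, which vanishes for $p\ne q$. As $n\ge3$, only $i=0$ contributes. The characters of $H^0(\Omega^n)$ lie in $c+K^\vee$, and only $c$ has weight one.
\end{proof}

Case (1) includes every $I$-function in \cite[Theorem~25]{CCIT19} for which $\X$ is projective.

\section{The Calabi--Yau Case}\label{sec:CY}

Consider a Calabi--Yau configuration, and put $\eta=e^{-\epsilon}$. For a face $\Gamma$ define
\[
D_{\Gamma,p}=\det\bigl(\text{coefficient of $y^{b'}$ in $I_b|_{z=1}$}\bigr)_{b,b'},
\qquad
T_\Gamma=(1-\eta)\sum_{p\ge0}\eta^p\log D_{\Gamma,p},
\]
where $b,b'$ run over the lattice points of $\relint\Gamma$ with $c\le p$. The constant term of the matrix is unitriangular, so the logarithm is defined. We will see that $(1-\eta)^{\dim\Gamma+1}T_\Gamma$ is a polynomial in $\eta$.

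\begin{thm}\label{thm:CY}
For a Calabi--Yau presentation of $\Y$ that satisfies condition $\flat$,
\[
\cF_\Y(\mu^S)=-\frac12\Res_{\epsilon=0}\;\epsilon^{n-2}e^{r\epsilon^2/12}
\sum_{\Gamma\le K}(-1)^{\dim\Gamma^*}\,T_\Gamma\sum_{\chi\in M\cap\relint\Gamma^*}\eta^{\chi(\be)}\;d\epsilon .
\]
\end{thm}

\begin{rmk}
Here $I^S_\Y=F+F'/z+O(z^{-2})$. If $\Y$ is connected with trivial generic stabilizer then $F$ is a scalar. The Dilaton Equation then identifies the left-hand side with $\cF_\Y(F'/F)-\frac1{24}\chi_{\rm orb}(\Y)\log F$.
\end{rmk}

\subsection{Properties of the Minors}

Let $h'$ lie in the closure of the chamber of $h$. Write $|_{h'}$ for the ring homomorphism that retains only the terms $a^\beta$ with $h'\cdot\beta=0$. Each cell $C$ of $h'$ is a configuration, with heights $h$. Let $T_C$ be its series for the full cone.

\begin{lem}\label{lem:cells}
We have $T_\Gamma|_{h'}=\sum T_C$, summed over the cells with $\relint C\subset\relint\Gamma$. Also $A|_{h'}=\sum A_C$ and $B|_{h'}=\sum B_C$, summed over the maximal cells.
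\end{lem}

\begin{proof}
Let $C$ be the smallest cell containing $b'$. Subtract a linear function from $h'$ so that it vanishes on $C$ and is positive elsewhere. If $y^{b'}$ occurs in the $l$th term of $I_b$ then $\sigma_l\subset C$. So $h'\cdot(l+w(b))=0$ exactly when $l$ and $w(b)$ are supported on $C$. The matrix thus becomes block triangular, and its diagonal blocks are the matrices of the cells.

A quasimap with $h'\cdot\beta=0$ maps to a point of the GIT quotient for $h'$. The fixed points of that quotient correspond to maximal cells $C$, and over the chart at $C$ we have the quasimap space of $C$. The second claim follows by localization.
\end{proof}

Taking $h'=0$ shows that $T_\Gamma$ depends only on the vectors in $\Gamma$. It also shows that $\prod_\Gamma D_{\Gamma,p}$ is the minor on all lattice points of $K$ with $c\le p$.

Give $x^b$ and $y^b$ degree $c(b)$, and give $z$ degree one. Then $I_b$ is homogeneous of degree $c(b)$, so $\mathbb S$ and $U$ preserve degree. Let $\Bbbk$ be an algebraically closed field containing $\Lambda$ and the $a_i$. Then $U$ is a graded isomorphism $\Bbbk[K\cap N][z]\cong H\otimes\Bbbk[z]$. Let $\mathsf d$ be the diagonal matrix of degrees of the $\phi_k$. Fix $i$, and define a polynomial matrix $\mathsf M(\lambda,z)$ by $x^{b_i}g_k=\sum_j\mathsf M_{jk}(\hat\lambda,z)g_j$.

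\begin{lem}\label{lem:trace}
We have $\displaystyle\partial_i\sum_\Gamma T_\Gamma\doteq-\frac{\eta}{(1-\eta)^{n+1}}\tr\bigl(\mathsf M(b_i,1-\eta^{-1})\,\eta^{\mathsf d}\bigr)$.
\end{lem}

\begin{proof}
Set $z=1$, and let $J(x^b)=a^{u-w(b)}I_b$. From \eqref{eq:I}, $\partial_iJ(x^b)=J(x^{b+b_i})$. Let $J_p$ be the truncation of $J$ to degrees at most $p$, in source and target. Its determinant is $\prod_\Gamma D_{\Gamma,p}$ times a monomial.

We compute $\tr(J_p^{-1}\partial_iJ_p)$ in the basis $\hat\lambda^\nu g_k$, where $\nu$ is a multi-index. The element $J(\hat\lambda^\nu g_k)=a^u\,\mathbb S(\lambda^\nu\phi_k)$ has no terms of degree below that of $\lambda^\nu\phi_k$. So the trace is the sum of the diagonal entries of multiplication by $x^{b_i}$, over basis elements of degree at most $p$.

We have $x^{b_i}\hat\lambda=(\hat\lambda-b_i)x^{b_i}$. The entry for $\hat\lambda^\nu g_k$ is therefore the coefficient of $\lambda^\nu$ in $(\lambda-b_i)^\nu\mathsf M_{kk}(\lambda,1)$. Here $\mathsf M_{kk}$ is a linear form in $(\lambda,z)$. Summing over $\nu$ with weight $\eta^{|\nu|}$ gives
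\[
\frac{1}{(1-\eta)^{n}}\Bigl(\mathsf M_{kk}(0,1)-\frac{\eta}{1-\eta}\mathsf M_{kk}(b_i,0)\Bigr)
=-\frac{\eta\,\mathsf M_{kk}(b_i,1-\eta^{-1})}{(1-\eta)^{n+1}}.\qedhere
\]
\end{proof}

By induction on faces, $(1-\eta)^{\dim\Gamma+1}T_\Gamma$ is a polynomial in $\eta$.

\subsection{A Formula for Toric Calabi--Yau Stacks}

For a cone $C\subset M_\RR$, let $S_C(\lambda)$ be the meromorphic function $\sum_{\chi\in M\cap C}e^{-\chi(\lambda)}$. Expand
\begin{equation}\label{eq:Psi}
\epsilon^ne^{-\epsilon c(\lambda)/12}\sum_{\Gamma\le K}T_\Gamma\,S_{\Gamma^*}(\lambda)
\end{equation}
in homogeneous functions of $(\epsilon,\lambda)$. The expansion has no terms of degree below $-1$. Let $\Psi$ be the part of degree one, which is polynomial in $\epsilon$.

\begin{prop}\label{prop:CY}
For every Calabi--Yau configuration, $\Psi\equiv2B-2\epsilon A\pmod{\epsilon^2}$.
\end{prop}

\begin{proof}
Let $\delta$ be the difference of the two sides, modulo $\epsilon^2$.

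\emph{Step 1: $\delta=0$ if the $b_i$ on the boundary of $K$ are linearly independent.} Proper faces then carry no relations, so $T_\Gamma=0$ for $\Gamma\ne K$, and each $Q_\beta$ is proper. Hence $A$ is independent of $\lambda$ and $B$ is linear. Every relation involves an interior vector, so it suffices to show that $\partial_i\delta\doteq0$ for each interior $b_i$.

The critical points $x_\alpha$ form the fibre over $\lambda$ of the finite flat map
\[
x\partial_xf\colon\operatorname{Spec}\Bbbk[K\cap N]\to N_\Bbbk .
\]
We specialize to $\lambda=b_i$. The toric boundary maps into the spans of the facets, so this fibre lies in the torus. It is reduced by generic smoothness: the equation $\sum_ja_jx^{b_j}b_j=b_i$ defines a smooth variety of pairs $(a,x)$, and the $a_j$ are algebraically independent. So $\Phi$ and $R$ are regular at $\lambda=b_i$, and Proposition~\ref{prop:Givental} can be specialized there. Let $\mathsf X$ be the diagonal matrix of the values $\mathsf X_\alpha=x_\alpha^{b_i}$ at $\lambda=b_i$.

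Split $N=\ZZ b_i\oplus\ker c$, and write $f=x^{b_i}(a_i+g(x'))$. At $\lambda=\ell b_i$ the critical point equations are $dg=0$ and $x^{b_i}(a_i+g)=\ell$. Hence $f_\alpha=\ell-\ell\log(\ell\mathsf X_\alpha)$. At $\ell=1$ we also get $\Delta_\alpha=\mathsf X_\alpha^{n-1}\operatorname{Hess}g$ and $\partial_i\log\mathsf X_\alpha=-\mathsf X_\alpha$. Thus
\begin{equation}\label{eq:dA}
\partial_iA\doteq\tfrac12\tr(\mathsf XR^1)-\tfrac{n-1}{48}\tr\mathsf X .
\end{equation}

Multiplying an integrand by $x^{b_i}$ replaces $\lambda$ by $\lambda-zb_i$. Therefore
\[
\Phi(\lambda,z)\,\mathsf M(\lambda,z)=\operatorname{diag}\bigl(e^{(f_\alpha(\lambda-zb_i)-f_\alpha(\lambda))/z}\bigr)\,\Phi(\lambda-zb_i,z).
\]
Put $\lambda=b_i$ and $z=1-\eta^{-1}$, and use the homogeneity $\Phi(s\lambda,sz)=\Phi(\lambda,z)s^{\mathsf d-n/2}$. We obtain
\begin{align*}
\tr\bigl(\mathsf M(b_i,1-\eta^{-1})\,\eta^{\mathsf d}\bigr)
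&=\eta^{n/2}e^{\epsilon/(1-\eta)-1}\tr\bigl(\mathsf X\,R(\eta-1)R(1-\eta^{-1})^{-1}\bigr)\\
&=\eta^{(n-1)/2}\bigl(1+\tfrac{\epsilon^2}{12}\bigr)\bigl(\tr\mathsf X+\epsilon^2\tr(\mathsf XR^1)\bigr)+O(\epsilon^3).
\end{align*}
Lemma~\ref{lem:trace} and \eqref{eq:dA} now give
\[
\epsilon^n\partial_iT_K\doteq-\epsilon^{-1}\tr\mathsf X-2\epsilon\,\partial_iA+O(\epsilon^2),
\qquad\text{so}\qquad
\partial_i\Psi\doteq\tfrac1{12}c(\lambda)\tr\mathsf X-2\epsilon\,\partial_iA .
\]

It remains to show that $\sum_\alpha x_\alpha^{b_i}=c(\lambda)\tr\mathsf X$ for all $\lambda$. Choose coordinates with $\lambda_1=c(\lambda)$. At a critical point, the first row and column of the Hessian matrix are both $\lambda$. So $\Delta=\lambda_1\Delta_1+\sum_{j,k}\lambda_j\lambda_k\Delta_{jk}$, with $\Delta_1,\Delta_{jk}\in\Bbbk[K\cap N]$ of degrees $n-1$ and $n-2$. For $P$ in the canonical module $\Bbbk[K^\circ\cap N]$, the trace $\sum_\alpha P(x_\alpha)/\Delta_\alpha$ is a polynomial in $\lambda$ of degree $\deg P-n$. Apply this to $x^{b_i}\Delta_1$ and $x^{b_i}\Delta_{jk}$. It shows that $\sum x_\alpha^{b_i}$ is a multiple of $c(\lambda)$, and setting $\lambda=b_i$ identifies the multiple.

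\emph{Step 2: products and subdivisions.} Replace $\Z$ by $\Z\times\CC$, with weight $\lambda_0$ on $\CC$. The matrices become block triangular in the new lattice coordinate, and \eqref{eq:Psi} is multiplied by
\[
\epsilon\,e^{-\epsilon\lambda_0/12}\Bigl(\frac{\eta}{1-\eta}+\frac1{1-e^{-\lambda_0}}\Bigr)
=\Bigl(1+\frac\epsilon{\lambda_0}\Bigr)(1+\text{terms of degree}\ge4).
\]
Meanwhile $(A,B)$ becomes $(A-B/\lambda_0,B)$. So $\delta$ is multiplied by $1+\epsilon/\lambda_0$.

Next, $\delta|_{h'}=\sum_D\delta_D$, summed over the maximal cells of $h'$. This follows from Lemma~\ref{lem:cells} and Brion's identity \cite{Brion}: if $\relint C\subset\relint\Gamma$, then $\sum_{D\supset C}S_{D^\vee\cap C^\perp}=S_{\Gamma^*}$.

\emph{Step 3: the general case.} Write the configuration as $\mathbf b\sqcup\tau$, where $\tau$ consists of the vectors that occur in no relation. We use induction on $\operatorname{rank}\LL$, and then on $|\tau|$. If $\LL=0$ there is nothing to prove. Otherwise let $\bar N$ be the quotient of $N$ by the saturated span of $\mathbf b$. Then $\tau$ maps to a basis of $\bar N_\QQ$.

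Complete $\tau$ to a projective fan in $\bar N$ by adding the vector $-\sum_{b\in\tau}b$. Whenever a cone has a box element not supported on $\tau$, subdivide stellarly at that element. This keeps the cone $\tau$ and projectivity, and lowers the indices of the subdivided cones, so the process stops. Lift the new ray vectors to the hyperplane $c=1$ in $N$. Each maximal cone $\tau'\ne\tau$ now has a vector on which all its box elements have coefficient zero. Hence the stack of $\mathbf b\sqcup\tau'$ is a product with $\CC$, and $\delta_{\mathbf b\sqcup\tau'}=0$ by Step~2 and induction.

Form a large configuration from $\mathbf b$, all the lifted ray vectors, and the vertices of a lattice simplex in $c=1$ that contains these in its interior. Step~1 applies to it. Let $h'$ be zero on $\mathbf b$, a generic positive ample support function on the ray vectors, and generic and very large on the vertices. Take the chamber that perturbs $h'$ by the given heights on $\mathbf b$.

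The maximal cells of $h'$ that contain $\mathbf b$ are the $\mathbf b\sqcup\tau'$. By genericity, relations within any cell involve only $\mathbf b$. So the other cells have relation lattices of smaller rank, and contribute zero by induction. Step~2 now gives $0=\delta_{\mathbf b\sqcup\tau}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CY}]
The function $S_{\Gamma^*}$ is the integral of the equivariant Todd class of $\overline O_\Gamma\subset V_K$, and Todd classes commute with open restriction \cite{EG}. So the $\Psi_\Gamma$ are the integrals of a compatible family, with $t=\epsilon$. The polynomials $\nu_\Gamma$ of Lemma~\ref{lem:faces} are linear forms. Proposition~\ref{prop:CY} identifies them as $2B_\Gamma-2\epsilon\bar A_\Gamma$. Then \eqref{eq:line} gives $\Psi|_{\lambda=-\epsilon\be}=-2\epsilon\,\cG$. Finally $c(\be)=r$, and Stanley reciprocity gives
\[
S_{\Gamma^*}(-\epsilon\be)=(-1)^{\dim\Gamma^*}\sum_{\chi\in M\cap\relint\Gamma^*}\eta^{\chi(\be)}.
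\]
Now apply Theorem~\ref{thm:main}(2).
\end{proof}

\subsection{Example 1: the quintic threefold}

This serves as a check. Take $S=\varnothing$, so that $n=5$ and only $\Gamma=K$ contributes. Let $C_0,\dots,C_4$ be the series of Zagier--Zinger \cite{ZZ}. Thus $C_0=F$, $C_1$ is the derivative of the mirror map with respect to $\log q$, $C_p=C_{4-p}$, and $C_0\cdots C_4=(1-5^5q)^{-1}$. Row reduction in the basis $\hat\lambda^\nu x^{k\be}$, $1\le k\le5$, gives
\[
(1-\eta)^5\,T_K=\sum_{p\ge0}\eta^{p+1}\log\bigl(C_0\cdots C_{\min(p,4)}\bigr).
\]
Theorem~\ref{thm:CY} becomes
\[
\cF_\Y(\mu)=-2\log C_0-\tfrac12\log C_1-\tfrac1{12}\log(1-5^5q).
\]
As $\chi(\Y)=-200$, this is the formula of \cite{BCOV,Zinger}.

\subsection{Example 2: a septic hypersurface in $\PP(1,1,1,1,3)$}

Here $\cE=\cO(7)$ is not convex, and $\Y$ is a Calabi--Yau threefold with one orbifold point. The ray vectors satisfy $b_1+\dots+b_4+3b_5=7\be$. Take $S=\{b\}$, where
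\[
b=2\be-b_5=\tfrac13(b_1+\dots+b_4)-\tfrac13\be .
\]
This lies in $K_W$, because no septic monomial contains the cube of the last coordinate. It is the extension used in \cite{JSZ}, and its variable inserts the age-one twisted class. It lies outside the fan of $\cE^\vee$, and $\cE$ has degree $-\frac13$ in the new direction.

Condition $\flat$ holds nevertheless, by Lemma~\ref{lem:flat}(2). Every non-zero relation involves either $\be$ or all six other vectors, so proper faces do not contribute. The genus-one potential, with any number of twisted insertions, is therefore
\[
\cF_\Y(\mu^S)=-\frac12\Res_{\epsilon=0}\;\epsilon^3e^{\epsilon^2/12}\,T_K\,d\epsilon .
\]

\end{document}
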